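\documentclass[final]{siamltex}
\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bR}{{\bf R}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ph}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\tht}{\theta}

\title{Euclidean Distortion of Balls in Groups of Polynomial Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that in a finitely generated group of polynomial growth that is not virtually abelian, the Euclidean distortion of the ball of radius $R$ is asymptotically equal to $\sqrt{\kappa\ln R}$, and we give a variational formula for $\kappa$. The same is done for nilpotent Lie groups and their nets, which answers a question of Ryoo. We always have $\kappa\ge 4$, this bound is best possible, and $\kappa=16/\pi$ for the discrete Heisenberg group with its standard generators.
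\end{abstract}

\section{Introduction}\label{S1}

Let $(B,d)$ be a metric space. Its Euclidean distortion $c_2(B)$ is the infimum of the numbers $D$ for which there is a map $f$ of $B$ into a Hilbert space with
\[d(x,y)\le \|f(x)-f(y)\|\le D\,d(x,y)\quad (x,y\in B).\]
Let $\Ga$ be a group of polynomial growth with a finite symmetric generating set $S$, and let $B_R$ be the ball of radius $R$ in the word metric. This paper is about the growth of $c_2(B_R)$ as $R\to\infty$.

If $\Ga$ is virtually abelian, then $c_2(B_R)$ stays bounded. We show that in all other cases
\[c_2(B_R)\sim\sqrt{\kappa\,\ln R}\quad\mbox{as}\quad R\to\infty,\]
where $\sim$ indicates that the quotient of the two sides tends to $1$ and $\kappa$ is the value of an extremal problem on the asymptotic cone of $\Ga$. The formula also holds for nonabelian simply connected nilpotent Lie groups with a left-invariant Riemannian metric and for nets in nonabelian Carnot groups. Whatever the group and the metric, $\kappa\ge 4$, and $4$ cannot be replaced by a larger number. In step two the extremal problem involves only linear and quadratic forms on the Lie algebra. For the discrete Heisenberg group we solve it for every generating set, and the standard generators give
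\[c_2(B_R)\sim\frac{4}{\sqrt{\pi}}\,\sqrt{\ln R}.\]
If $\Ga$ is nilpotent, then $\kappa$ is determined by the asymptotic cone. An example will show that this is no longer true for virtually nilpotent groups.

The order of magnitude of $c_2(B_R)$ is known. The bound $O(\sqrt{\ln R})$ comes from Assouad's embedding theorem \cite{As}. A lower bound of the same order was proved for the Heisenberg group by Austin, Naor, and Tessera \cite{ANT}, who used its unitary representations, and was extended to uniformly convex targets by Lafforgue and Naor \cite{LN}. For torsion-free nilpotent groups, Li \cite{Li} obtained a positive power of $\ln R$. The best result so far is Ryoo's \cite{Ry}: for all groups considered here,
\[C_1\sqrt{\ln R}\le c_2(B_R)\le C_2\sqrt{\ln R}\]
with different positive constants depending on the group. Ryoo \cite[Question 21]{Ry} asked for the precise asymptotics and, specifically, whether in each of the three settings above there is a constant $c$ attached to the group such that the distortion is $c\sqrt{\ln R}$ up to universal factors. Our theorem gives this for large $R$ with the factor $1+o(1)$. The restriction to large $R$ cannot be dropped for word metrics (see the remark after Corollary \ref{C73}). As far as we know, even the existence of the limit of $c_2(B_R)/\sqrt{\ln R}$ had not been established for any of these groups.

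The proof rests on rescaling. We replace maps on a discrete space by step functions and pass to a limit problem that does not depend on $R$, a device familiar from Widom's treatment of large Toeplitz matrices (see \cite{BV}). In our situation about $\ln R$ scales contribute, and they must be separated without losing a constant factor. This is done with long overlapping spectral windows of a sub-Laplacian. In the other direction we superpose dilates of a near-extremizer, in the manner of Assouad. Averaging an embedding over translations is a technique that goes back to \cite{AMM}. Apart from the theorems of Gromov \cite{Gr} and Malcev, the main results we quote are Pansu's theorem on large balls and the boundedness of second order Riesz transforms.

\section{The Limit Problem}\label{S2}

Let $G$ be a connected and simply connected nilpotent Lie group of step $s\ge2$. We identify $G$ with its Lie algebra through the exponential map, so that $0$ is the identity and $x^{-1}=-x$. Write $G=V_1\oplus\cdots\oplus V_s$, where $V_k\oplus\cdots\oplus V_s$ is the $k$th term of the lower central series. Put $V=V_1$ and denote by $\bar x$ the component of $x$ in $V$. Let $\de_t$ be the linear map that multiplies $V_k$ by $t^k$, and let $t^\nu$ be its determinant. The product
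\[x\circ_t y=\de_{1/t}\big((\de_tx)(\de_ty)\big)\]
is a polynomial in $x$, $y$, $1/t$. Its limit $x*y$ as $t\to\infty$ is the law of a Carnot group $N$, on which the $\de_t$ are automorphisms. For all these products, Lebesgue measure is a Haar measure and $x\mapsto\bar x$ is a homomorphism.

Let $K\subset V$ be the unit ball of a norm $\|\cdot\|_K$. A Lipschitz path $\ga$ is horizontal if its velocity $c(\tau)$, left-translated to the identity, lies in $V$. Its length is $\int\|c(\tau)\|_K\,d\tau$, and if it runs from $0$ to $x$, then $\int c(\tau)\,d\tau=\bar x$. We denote the least length of such a path by $|x|$ in the group $G$ and by $|x|_*$ in the group $N$. Thus $|\de_tx|_*=t|x|_*$, and $|v|=|v|_*=\|v\|_K$ for $v\in V$.

We consider three kinds of metric spaces $(M,d)$. Each comes with a Borel map $p:G\to M$ and a map $q:M\to G$.

(a) $M=\Ga$ is a group of polynomial growth, not virtually abelian, with the word metric of $S$. By the theorems of Gromov and Malcev, $\Ga$ has a subgroup $H$ of finite index that is a lattice in a group $G$ as above. Choose a bounded Borel set $\Om\ni0$ such that the sets $h\Om$ ($h\in H$) partition $G$, and normalize the measure so that $|\Om|=1$. Choose also a set $\Ga_0$ of representatives of the cosets $H\ga$. We put $p(h\om)=h$ for $\om\in\Om$ and $q(hb)=h$ for $b\in\Ga_0$.

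(b) $M=G$ with a left-invariant Riemannian metric. Here $p$ and $q$ are the identity, and $K$ is the image of the Riemannian unit ball of the Lie algebra under $x\mapsto\bar x$.

(c) $K$ is arbitrary and $M$ is a maximal $1$-separated subset of $G$ for the metric $|x^{-1}y|$. Here $q$ is the inclusion and $p$ is a nearest point map.

Pansu's theorem (see \cite{Pa} and \cite[Theorem 6.2]{Br}) states that $|x|/|x|_*\to1$ and $d(p(0),p(x))/|x|_*\to1$ as $x\to\infty$. In case (a) this holds for a unique $K$, which we fix. It follows that
\begin{equation}\label{P1}
|\de_tx|/t\to|x|_*\quad(t\to\infty)
\end{equation}
uniformly on compact sets, and that for every $\eps>0$ there is a $C_\eps$ with
\begin{equation}\label{P2}
\begin{aligned}
\big|\,d(p(x),p(y))-|x^{-1}y|\,\big|&\le\eps|x^{-1}y|+C_\eps,\\
\big|\,|q(m)^{-1}q(m')|-d(m,m')\,\big|&\le\eps\, d(m,m')+C_\eps.
\end{aligned}
\end{equation}
These inequalities are also true with $|\cdot|_*$ in place of $|\cdot|$. We let $B_R$ be the ball of radius $R$ in $M$ centered at $o=p(0)$.

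For a nonnegative quadratic form $Q$ on $V$, put $\La_0(Q)=\max_{v\in K}Q(v)$. In cases (b) and (c) we set $\La=\La_0$. In case (a), call $u:\Ga\to V$ a placement if $u(h\ga)=\bar h+u(\ga)$ for $h\in H$, $\ga\in\Ga$ (compare the periodic realizations of \cite{KS}), and set
\[\La(Q)=\inf_u\ \max_{\ga\in\Ga,\,a\in S}Q\big(u(\ga a)-u(\ga)\big),\]
the infimum being over all placements. The maximum involves only finitely many different numbers.

\begin{lem}\label{L21}
The function $\La$ is monotone, positively homogeneous, and continuous, and $\La\ge\La_0$. In case {\rm (a)} the following statements hold.

{\rm (i)} $\La(Q)$ is the infimum of $\max_{\ga,a}\|\be(\ga a)-\be(\ga)\|^2$ over all maps $\be$ of $\Ga$ into a Hilbert space such that $\be(h\ga)=A\bar h+\be(\ga)$ for some real-linear map $A$ with $\|Av\|^2=Q(v)$.

{\rm (ii)} If $\Ga$ is nilpotent, then $\La=\La_0$.
\end{lem}

{\em Proof.} Only case (a) needs an argument. A placement $u$ gives the map $\be=Au$. Conversely, projecting $\be$ orthogonally onto the real subspace $AV$ does not increase distances and produces a map of the form $Au$. This proves (i). Monotonicity and homogeneity are clear from the definition. Taking direct sums in (i) we see that $\La$ is subadditive, and these three properties imply continuity.

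If a placement has the maximum $\la$, then $Q(\bar h)\le\la\,d(o,h)^2$ for $h\in H$. For $h=p(tv)$ we have $\bar h=tv+O(1)$ and $d(o,h)=t\|v\|_K+o(t)$ as $t\to\infty$. Hence $\La\ge\La_0$. If $\Ga$ is nilpotent, then $\Ga$ modulo its torsion subgroup is a lattice in $G$ containing $H$, so $h\mapsto\bar h$ extends to a homomorphism $u:\Ga\to V$. This is a placement. If $a\in S$ and $a^n\in H$, then $n\|u(a)\|_K\le|a^n|\le n+o(n)$ by (\ref{P2}). Thus $u(S)\subset K$ and $\La\le\La_0$. $\quad\square$

In the situation of (ii), $K$ is the convex hull of $u(S)$; see \cite{Pa}, \cite{Br}.

Let $U$ be a strongly continuous unitary representation of $N$, and let $X_v$ be the generator of the group $U(\tau v)$. Suppose $w$ lies in the domain of $X_v$ for all $v\in V$. Testing against smooth vectors one sees that $X_vw$ is linear in $v$ and that
\begin{equation}\label{path}
\frac{d}{d\tau}\,U(\ga(\tau))w=U(\ga(\tau))X_{c(\tau)}w
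\end{equation}
along horizontal paths. The same applies to representations of $G$. We put
\[Q_w(v)=\|X_vw\|^2,\qquad I_w(z)=\int_0^\infty\|U(\de_tz)w-w\|^2\,\frac{dt}{t^3},\]
and we let $\Sigma$ be the compact set $\{z:\bar z=0,\ |z|_*=1\}$. The pair $(U,w)$ is called admissible if $I_w\ge1$ on $\Sigma$. Our constant is
\[\kappa=\inf\{\La(Q_w):(U,w)\ \mbox{is admissible}\}.\]
It is finite. Indeed, for a nonzero $w\in C_c^\infty(N)$ in the right regular representation, $I_w$ is positive and lower semicontinuous on $\Sigma$, so a multiple of $w$ is admissible.

\section{An Embedding}\label{S3}

We first replace an admissible pair by a test function.

\begin{lem}\label{L31}
For every $\eps>0$ there exist $T>1$, $\eta>0$, and a smooth compactly supported function $\ph$ on $N$ with values in a Hilbert space such that the form
\[Q(v)=\int\big\|\partial_\tau\ph(y*\tau v)|_{\tau=0}\big\|^2dy\]
satisfies $\La(Q)<\kappa+\eps$ and
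\begin{equation}\label{test}
\int_{1/T}^T\int\|\ph(y*\de_\si\xi)-\ph(y)\|^2\,dy\,\frac{d\si}{\si^3}>1
\quad\mbox{if}\quad|\xi|_*=1,\ \|\bar\xi\|_K\le\eta.
\end{equation}
\end{lem}

{\em Proof.} Choose $(U,w)$ with $\La(Q_w)<\kappa+\eps$ and $I_w>1$ on $\Sigma$. By compactness there is a $T$ such that $\int_{1/T}^T\|U(\de_\si\xi)w-w\|^2\si^{-3}d\si>1$ for $\xi\in\Sigma$. By continuity this remains true on the compact set occurring in (\ref{test}) if $\eta$ is small.

Take $\chi\in C_c^\infty(N)$ of $L^2$ norm $1$, and put $\chi_r=r^{-\nu/2}\chi\circ\de_{1/r}$ and $\ph_r(y)=\chi_r(y)U(y)w$. In the identity
\[\ph_r(y*x)-\ph_r(y)=\chi_r(y*x)U(y)(U(x)w-w)+(\chi_r(y*x)-\chi_r(y))U(y)w,\]
the first term on the right has the $L^2$ norm $\|U(x)w-w\|$ and the second has the norm $O(|x|_*/r)$. Let $\ph$ be the left convolution of $\ph_r$ with a smooth probability density supported near $0$. Left convolution is a contraction that commutes with right translations, so $Q(v)^{1/2}\le Q_w(v)^{1/2}+O(\|v\|_K/r)$. Moreover, $\ph$ can be made as close to $\ph_r$ in $L^2$ as we please. For large $r$ we obtain both assertions. $\quad\square$

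\begin{prop}\label{P32}
We have $\limsup_{R\to\infty}c_2(B_R)^2/\ln R\le\kappa$.
\end{prop}

{\em Proof.} Fix $\eps\in(0,1/2)$ and take $T,\eta,\ph,Q$ from Lemma \ref{L31}. Give $V$ a Euclidean norm $\|\cdot\|\ge\|\cdot\|_K$. For $x\in G$, let $\Phi(x)$ be the pair formed by the vector $\bar x/\eta$ and the function
\[(t,y)\mapsto t^{1-\nu/2}\ph(\de_{1/t}(yx)),\]
regarded as an element of the $L^2$ space over $[1,3TR]\times G$ with the measure $dy\,dt/t$. Then $\|\Phi(x)-\Phi(x')\|^2=\psi(x^{-1}x')$, where
\[\psi(x)=\frac{\|\bar x\|^2}{\eta^2}+\int_1^{3TR}t^2\int\|\ph(y\circ_t\de_{1/t}x)-\ph(y)\|^2\,dy\,\frac{dt}{t}.\]

Let $x=\de_r\xi$ with $|\xi|_*=1$ and $T\le r\le3R$. If $\|\bar\xi\|_K>\eta$, the first term of $\psi(x)$ is at least $r^2$. Otherwise we substitute $t=r/\si$ and get
\[\psi(x)\ge r^2\int_{1/T}^T\int\|\ph(y\circ_{r/\si}\de_\si\xi)-\ph(y)\|^2\,dy\,\frac{d\si}{\si^3}.\]
As $r\to\infty$, the double integral tends to the one in (\ref{test}), uniformly in $\xi$. Hence there is an $r_0$ independent of $R$ such that
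\begin{equation}\label{low}
\psi(x)\ge|x|_*^2\quad\mbox{for}\quad r_0\le|x|_*\le3R.
\end{equation}

A path with left-translated velocity $c$, horizontal or not, is mapped by $\Phi$ to a curve of squared speed
\[E_R(c)=\frac{\|\bar c\|^2}{\eta^2}+\int_1^{3TR}\int\big\|\partial_\tau\ph(y\circ_t\tau t\de_{1/t}c)|_{\tau=0}\big\|^2\,dy\,\frac{dt}{t}.\]
Since $t\de_{1/t}c\to\bar c$ as $t\to\infty$, the inner integral tends to $Q(\bar c)$. Therefore $E_R(c)/\ln R\to Q(\bar c)$, uniformly for bounded $c$. In cases (b) and (c) it follows that the squared Lipschitz constant of $\Phi\circ q$ is at most $(\kappa+\eps)\ln R$ for large $R$.

In case (a), choose a placement $u$ whose maximum is less than $\kappa+\eps$ and redefine $q(hb)$ as the product $h\,u(b)$ in $G$. This does not affect (\ref{P2}). The elements $x=q(\ga)^{-1}q(\ga a)$ with $\ga\in\Ga$, $a\in S$ form a finite set, and $\bar x=u(\ga a)-u(\ga)$. The path $\tau\mapsto\tau x$ shows that $\psi(x)\le E_R(x)$. So we get the same bound for the Lipschitz constant.

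By (\ref{P2}) and (\ref{low}) there is an $L$ independent of $R$ such that points of $B_R$ at a distance $d\ge L$ are mapped by $\Phi\circ q$ to points at a distance of at least $(1-\eps)d$. It remains to add, as a direct summand, a fixed Lipschitz map that does not contract distances smaller than $L$. In cases (a) and (c) we send the points of $M$ to orthogonal vectors of length $L$. In case (b) we take a large multiple of $x\mapsto\chi(\cdot\,x)\in L^2(G)$ with a nonzero $\chi\in C_c^\infty(G)$. This map induces a left-invariant distance, and it is an injective immersion because no nontrivial right translation preserves $\chi$. Altogether, $(1-\eps)^2c_2(B_R)^2\le(\kappa+\eps)\ln R+O(1)$. $\quad\square$

\section{Separation of Scales}\label{S4}

In this section and the next, $U$ is the right regular representation of $G$ on $L^2(G;\ell^2)$, that is, $(U(x)g)(y)=g(yx)$. Let $\De=\sum_iX_{v_i}^*X_{v_i}$, where $\{v_i\}$ is a basis of $V$. For $v\in K$ we have
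\begin{equation}\label{riesz}
\|X_vg\|\le C\|\De^{1/2}g\|,\qquad\|\De^{1/2}X_vg\|\le C\|\De g\|.
\end{equation}
The first inequality is trivial. The second is the theorem that the Riesz transforms $X_{v_i}X_{v_j}\De^{-1}$ of a sub-Laplacian on a connected nilpotent Lie group are bounded on $L^2$; see \cite{ERS}. We deduce that
\begin{equation}\label{diff}
\begin{aligned}
\|(U(x)-1)g\|&\le C\,|x|\,\|\De^{1/2}g\|,\\
\|(U(z)-1)g\|&\le C\,|z|^2\,\|\De g\|\quad\mbox{if}\ \bar z=0.
\end{aligned}
\end{equation}
To get the first line, integrate (\ref{path}) along a shortest path. If $\bar z=0$, then $\int X_{c(\tau)}g\,d\tau=0$, so that $(U(z)-1)g=\int(U(\ga(\tau))-1)X_{c(\tau)}g\,d\tau$, and the second line follows from the first and (\ref{riesz}).

Let $P_j$ ($j\ge1$) be the spectral projection of $\De^{1/2}$ for the interval $(e^{-j-1},e^{-j}]$, and let $P_0$ be the one for $(e^{-1},\infty)$. Since $\De$ is injective, $\sum P_j=1$. For a natural number $\ell$ we define the windows
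\[\Pi_n=P_n+P_{n+1}+\cdots+P_{n+\ell-1}\quad(n\ge1).\]

\begin{lem}\label{L41}
There is a constant $C$ independent of $\ell$ such that for all $g$ in the domain of $\De^{1/2}$, all $v\in K$, and all $z\in\Sigma$,
\begin{gather}
\sum_{n\ge1}\|X_v\Pi_ng-\Pi_nX_vg\|^2\le C\|\De^{1/2}g\|^2,\label{hor}\\
\sum_{n\ge1}\int_n^{n+\ell}e^{-2\rho}\,\|(U(\de_{e^\rho}z)-1)(g-\Pi_ng)\|^2\,d\rho\le C\|\De^{1/2}g\|^2.\label{ver}
\end{gather}
\end{lem}

{\em Proof.} Put $a_j=\|\De^{1/2}P_jg\|$ and $b_n=\sum_je^{-|j-n|}a_j$. Then $\|P_jg\|\le e^{j+1}a_j$, and Young's inequality gives $\sum b_n^2\le C\|\De^{1/2}g\|^2$. We claim that
\[\|P_kX_vP_jg\|\le Ce^{-|j-k|}a_j.\]
For $k=j$ this is the first inequality of (\ref{riesz}). For $k>j$ it follows from $\|P_kX_v\|=\|X_vP_k\|\le Ce^{-k}$. For $k<j$ the left side is at most
\[e^{k+1}\|\De^{1/2}X_vP_jg\|\le Ce^k\|\De P_jg\|\le Ce^{k-j}a_j.\]
Now $X_v\Pi_ng-\Pi_nX_vg$ is the sum of the terms $\pm P_kX_vP_jg$ in which exactly one of $j,k$ belongs to $[n,n+\ell)$. In each of them $n$ or $n+\ell$ lies between $j$ and $k$. The norm of the sum is therefore at most $C(b_n+b_{n+\ell})$, which proves (\ref{hor}).

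By (\ref{P1}), $|\de_{e^\rho}z|\le Ce^\rho$ for $\rho\ge0$. Using the trivial bound $2\|P_jg\|$ for $j\le\rho$ and the second line of (\ref{diff}) for $j>\rho$, we obtain
\[e^{-\rho}\,\|(U(\de_{e^\rho}z)-1)P_jg\|\le Ce^{-|j-\rho|}a_j.\]
If $n\le\rho\le n+\ell$, the sum of the right sides over $j\notin[n,n+\ell)$ is at most $C(e^{n-\rho}b_n+e^{\rho-n-\ell}b_{n+\ell})$. So the $n$th integral in (\ref{ver}) does not exceed $C(b_n^2+b_{n+\ell}^2)$. $\quad\square$

From now on $R$ runs through a sequence tending to infinity, and we put
\[n_0=\lceil\ln\ln R\rceil,\qquad P=\sum_{j\ge n_0}P_j.\]

\begin{prop}\label{P42}
Let $g=g_R$ satisfy $\|\De^{1/2}g\|^2=O(\ln R)$ and
\begin{equation}\label{exp}
\|(U(x)-1)g\|\ge(1-o(1))\,|x|_*\quad\mbox{uniformly for}\quad\ln R\le|x|_*\le\frac{R}{\ln R}.
\end{equation}
If $\|PX_vg\|^2/\ln R\to Q(v)$ for all $v\in V$, then $\kappa\le\La(Q)$.
\end{prop}

{\em Proof.} Fix $\ell$; the constants $C$ will not depend on it. Let $\mathcal N$ be the set of integers $n$ with $n_0\le n\le\ln R-\ln\ln R-\ell$. It has $(1+o(1))\ln R$ elements. Define a map into a direct sum of copies of $L^2(G;\ell^2)$ by
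\[W_R(x)=\frac{1}{\sqrt{\ell\ln R}}\,\big(e^{-n}U(\de_{e^n}x)\Pi_ng\big)_{n\in\mathcal N}.\]
Each $P_j$ occurs in at most $\ell$ windows, so $\sum_n\|\De^{1/2}\Pi_ng\|^2\le C\ell\ln R$. Consequently $\|W_R(x)\|=\|W_R(0)\|\le Ce^\ell$. From (\ref{diff}) and (\ref{P1}) we also get
\[\|W_R(x)-W_R(y)\|\le C\max_{n\in\mathcal N}e^{-n}|\de_{e^n}(x^{-1}\circ_{e^n}y)|\le C|x^{-1}*y|_*+o(1)\]
uniformly on compact sets. In $\langle W_R(y),W_R(x)\rangle$, the $n$th term is unchanged if the pair $(y,x)$ is replaced by $(x^{-1}\circ_{e^n}y,0)$. Since $x^{-1}\circ_ty\to x^{-1}*y$, the same estimate shows that
\[\langle W_R(y),W_R(x)\rangle=\langle W_R(x^{-1}*y),W_R(0)\rangle+o(1).\]
By the Arzel\`a-Ascoli argument, a subsequence of the functions $\langle W_R(\cdot),W_R(0)\rangle$ converges locally uniformly, and the limit is a continuous positive definite function on $N$. The GNS construction provides a unitary representation $U'$ of $N$ and a vector $w$ such that, locally uniformly,
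\[\|U'(x)w-w\|=\lim\|W_R(x)-W_R(0)\|.\]

For $v\in K$ we have
\[\|W_R(\tau v)-W_R(0)\|^2\le\frac{\tau^2}{\ell\ln R}\sum_{n\in\mathcal N}\|X_v\Pi_ng\|^2,
\qquad\sum_{n\in\mathcal N}\|\Pi_nX_vg\|^2\le\ell\,\|PX_vg\|^2.\]
Together with (\ref{hor}) this gives $\|U'(\tau v)w-w\|\le|\tau|(Q(v)^{1/2}+C\ell^{-1/2})$. Hence $w$ lies in the domains of the horizontal generators of $U'$, and
\[Q_w(v)^{1/2}\le Q(v)^{1/2}+C\ell^{-1/2}\quad(v\in K).\]

For $z\in\Sigma$ we have
\[\int_1^{e^\ell}\!\|W_R(\de_\si z)-W_R(0)\|^2\frac{d\si}{\si^3}
=\frac{1}{\ell\ln R}\sum_{n\in\mathcal N}\int_n^{n+\ell}\!e^{-2\rho}\|(U(\de_{e^\rho}z)-1)\Pi_ng\|^2d\rho.\]
With $g$ in place of $\Pi_ng$, the right side is at least $1-o(1)$ by (\ref{exp}). With $g-\Pi_ng$ in place of $\Pi_ng$, it is at most $C/\ell$ by (\ref{ver}). Minkowski's inequality yields $I_w(z)^{1/2}\ge1-C\ell^{-1/2}$. Thus $\kappa\le(1-C\ell^{-1/2})^{-2}\La(Q_w)$ for large $\ell$. We let $\ell\to\infty$ and use Lemma \ref{L21}. $\quad\square$

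\section{The Asymptotic Formula}\label{S5}

In case (a) we need one more fact, which says that low frequencies do not notice how a sequence is turned into a function. For a bounded Borel function $\tht$ on $G$ with compact support, define $J_\tht:\ell^2(H;\ell^2)\to L^2(G;\ell^2)$ by
\[(J_\tht\phi)(y)=\sum_{h\in H}\tht(h^{-1}y)\phi(h).\]
We write $J$ for the isometry obtained when $\tht$ is the indicator function of $\Om$.

\begin{lem}\label{L51}
For each $\tht$, the norm of $PJ_\tht-(\int\tht)PJ$ tends to zero as $R\to\infty$.
\end{lem}

{\em Proof.} We may assume that $\tht$ is real and $\int\tht=0$. Then
\[(J_\tht^*g)(h)=\int_\Om\int_G\tht(\om x)\big(g(h\om x)-g(h\om)\big)\,dx\,d\om.\]
Only the points $x$ of a fixed bounded set $E$ contribute. The Cauchy-Schwarz inequality and summation over $h$ give $\|J_\tht^*g\|^2\le C\int_E\|(U(x)-1)g\|^2dx$. By (\ref{diff}), $\|J_\tht^*P\|\le Ce^{-n_0}$. $\quad\square$

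\begin{thm}\label{T52}
In each of the cases {\rm (a)}, {\rm (b)}, {\rm (c)},
\[\lim_{R\to\infty}\frac{c_2(B_R)^2}{\ln R}=\kappa.\]
\end{thm}

{\em Proof.} Let $\la$ be the lower limit. By Proposition \ref{P32} it is finite, and we must show that $\kappa\le\la$. Along a sequence of radii choose $f:B_R\to\ell^2$ with
\[d(m,m')\le\|f(m)-f(m')\|\le D\,d(m,m'),\qquad D^2=(\la+o(1))\ln R.\]

We first make $f$ square integrable. The Gaussian kernel is positive definite, so there is a map $\mathcal T:\ell^2\to\ell^2$ with $\langle\mathcal T\xi,\mathcal T\xi'\rangle=\frac12R^2\exp(-\|\xi-\xi'\|^2/R^2)$. Put $\chi(m)=\max(0,1-d(o,m)/R)$. Let $F(m)=\chi(m)\mathcal T(f(m))$ on $B_R$ and $F=0$ elsewhere. Then
\[\|F(m)-F(m')\|^2=\chi(m)\chi(m')R^2\big(1-e^{-\|f(m)-f(m')\|^2/R^2}\big)+\frac{R^2}{2}\big(\chi(m)-\chi(m')\big)^2.\]
This vanishes unless $m$ or $m'$ is in $B_R$, and with $d=d(m,m')$ we have
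\begin{equation}\label{F}
\chi(m)\chi(m')R^2\big(1-e^{-d^2/R^2}\big)\le\|F(m)-F(m')\|^2\le\big(D^2\chi(m)\chi(m')+1\big)d^2.
\end{equation}
Let $Y$ be the $L^2$ norm of $\chi\circ p$, and put $g^0=(F\circ p)/Y$. By (\ref{P2}), both $Y^2$ and the measure of $p^{-1}(B_R)$ are of the exact order $R^\nu$. We apply (\ref{F}) to $m=p(yx)$, $m'=p(y)$ and integrate over $y$. The upper estimate gives
\begin{equation}\label{up}
\|(U(x)-1)g^0\|\le(D+C)\big((1+\eps)|x|+C_\eps\big).
\end{equation}
If $\ln R\le|x|_*\le R/\ln R$, then $d=(1+o(1))|x|_*=o(R)$ uniformly in $x$ and $y$, and hence
\[\int\chi(p(yx))\chi(p(y))\,dy=Y^2-\frac12\int\big(\chi(p(yx))-\chi(p(y))\big)^2dy=(1-o(1))Y^2.\]
So the lower estimate in (\ref{F}) shows that $g^0$ satisfies (\ref{exp}).

Fix a probability density $k\in C_c^\infty(G)$ and put $g=\int k(x)U(x)g^0\,dx$. Then $X_vg=\int k_v(x)(U(x)-1)g^0\,dx$, where $k_v(x)=\partial_\tau k((-\tau v)x)|_{\tau=0}$ has mean zero. From (\ref{up}) we infer that $\|g-g^0\|$ and $\|\De^{1/2}g\|$ are $O(D)$. As $D=o(\ln R)$, the function $g$ also satisfies (\ref{exp}). Passing to a subsequence, we may assume that $\|PX_vg\|^2/\ln R$ converges to a form $Q(v)$. By Proposition \ref{P42} it suffices to prove that $\La(Q)\le\la$.

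The first line of (\ref{diff}) implies $\|P(U(x)-1)\|\le C|x|e^{-n_0}$. For fixed $v\in V$ we therefore have
\[P(U(v)-1)g^0=P(U(v)-1)g+o(D)=\int_0^1PU(\tau v)X_vg\,d\tau+o(D)=PX_vg+o(D),\]
and so
\begin{equation}\label{Q}
Q(v)=\lim\|P(U(v)-1)g^0\|^2/\ln R.
\end{equation}
Now (\ref{up}) gives $Q(v)\le\la((1+\eps)\|v\|_K+C_\eps)^2$. Replacing $v$ by $tv$ and letting $t\to\infty$ and then $\eps\to0$, we get $\La_0(Q)\le\la$. This settles cases (b) and (c).

Consider case (a), in which $o$ is the identity of $\Ga$. Define $F_\ga\in\ell^2(H;\ell^2)$ by $F_\ga(h)=F(h\ga)/Y$, so that $g^0=JF_o$, and put
\[\be_R(\ga)=PJ(F_\ga-F_o).\]
For fixed $\ga$ we have $|\chi(h\ga)-\chi(h)|=O(1/R)$ and thus $\sum_h\chi(h\ga)^2=(1+o(1))Y^2$. By (\ref{F}),
\[\|F_{\ga a}-F_\ga\|^2\le(1+o(1))D^2+O(1)\quad(a\in S).\]
In particular, $\|F_\ga-F_o\|=O(D)$. For $h\in H$ we have $J(F_{h\ga}-F_h)=J_\tht(F_\ga-F_o)$, where $\tht$ is the indicator function of $h^{-1}\Om$. Lemma \ref{L51} gives
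\[\be_R(h\ga)=\be_R(h)+\be_R(\ga)+o(D).\]
Pass to a subsequence along which all the numbers $\langle\be_R(\ga),\be_R(\ga')\rangle/\ln R$ converge. Their limits are the inner products of vectors $\be(\ga)$ in some Hilbert space, and
\[\be(h\ga)=\be(h)+\be(\ga),\qquad\|\be(\ga a)-\be(\ga)\|^2\le\la.\]
A homomorphism of the lattice $H$ into a real vector space has the form $h\mapsto A\bar h$ with a linear map $A$. Thus $\be(h)=A\bar h$.

It remains to identify $A$. Fix $v\in V$ and let $\Om_h=\{\om\in\Om:\om v\in h\Om\}$. Only finitely many of these sets are nonempty. Denoting their indicator functions by $\tht_h$, we have
\[(U(v)-1)g^0=\sum_hJ_{\tht_h}(F_h-F_o).\]
Lemma \ref{L51} and (\ref{Q}) show that $Q(v)=\|A\sum_h|\Om_h|\,\bar h\|^2$. The equation $\om v=h\om'$ defines a measure preserving bijection $\om\mapsto\om'$ of $\Om$, namely right translation by $v$ on $H\backslash G$. Integrating $\bar\om+v=\bar h+\bar\om'$ over $\Om$ we get $\sum_h|\Om_h|\,\bar h=v$. So $Q(v)=\|Av\|^2$, and Lemma \ref{L21}(i) yields $\La(Q)\le\la$. $\quad\square$

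In case (c) none of the constants depends on the choice of the net, which may therefore vary with $R$. In particular, the theorem applies to maximal $1$-separated subsets of the ball of radius $R$ in a Carnot group, since these extend to nets of the whole group.

\section{A Universal Lower Bound}\label{S6}

The key estimate (\ref{iso}) in the following proof is a version of the isoholonomic inequality for geometric phases; see \cite{Mo}, \cite{So}. We derive it in the form we need.

\begin{thm}\label{T61}
In each of the cases {\rm (a)}, {\rm (b)}, {\rm (c)} we have $\kappa\ge4$, and $\kappa>4$ if $s\ge3$.
\end{thm}

{\em Proof.} Let $(U,w)$ be admissible. Take $z\in V_s$ with $|z|_*=1$ and a horizontal path $\ga:[0,1]\to N$ from $0$ to $z$ with velocity $c(\tau)\in K$. Note that $\int_0^1c(\tau)\,d\tau=0$. Write $U(\tau z)=\int_\bR e^{i\tau\la}dE(\la)$. Since $z$ is central, the projections $E(B)$ commute with $U$. Put $w_B=E(B)w$ and consider the measures
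\[\mu(B)=\|w_B\|^2,\qquad\mathcal E(B)=\int_0^1\|X_{c(\tau)}w_B\|^2d\tau.\]
Clearly $\mathcal E(\bR)\le\La_0(Q_w)\le\La(Q_w)$. We claim that if $t>0$ and $B$ is a bounded Borel subset of $(0,\infty)$ or of $(-\infty,0)$, then
\begin{equation}\label{iso}
t^2\mathcal E(B)\ge\int_Bt^s|\la|\,\big(2\pi-t^s|\la|\big)\,d\mu(\la).
\end{equation}

Let $\Theta=t^s\int_B\la\,dE(\la)$ and $y(\tau)=U(\de_t\ga(\tau))w_B$. Then $y(1)=e^{i\Theta}y(0)$, so $e^{-i\tau\Theta}y(\tau)$ is periodic. Let $y_n$ be its Fourier coefficients. By (\ref{path}) and Parseval's identity,
\[t^2\mathcal E(B)=\int_0^1\|y'(\tau)\|^2d\tau=\sum_n\|(\Theta+2\pi n)y_n\|^2\]
and
\[\sum_n\big\langle i(\Theta+2\pi n)y_n,(2\Theta-2\pi)y_n\big\rangle
=t\int_0^1\big\langle X_{c(\tau)}w_B,(2\Theta-2\pi)w_B\big\rangle\,d\tau=0.\]
We now use the identity
\[(\Theta+2\pi n)^2=4\pi^2n(n+1)+(2\Theta-2\pi)(\Theta+2\pi n)+\Theta(2\pi-\Theta).\]
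Since $n(n+1)\ge0$, it follows that $t^2\mathcal E(B)\ge\langle\Theta(2\pi-\Theta)w_B,w_B\rangle$. This is (\ref{iso}) for $B\subset(0,\infty)$. For $B\subset(-\infty,0)$ we argue in the same way with $-\Theta$ and $-n$ in the identity.

Put $\al=2/s$ and fix $\tht\in(0,2\pi)$. Split $\bR\setminus\{0\}$ into intervals on which $|\la|$ varies by a factor of at most $1+\eps$, and apply (\ref{iso}) to each of them with $t$ chosen so that $t^s|\la|=\tht$ at an endpoint. Summing and letting $\eps\to0$ we obtain
\[\mathcal E(\bR)\ge\tht^{1-\al}(2\pi-\tht)\int|\la|^\al d\mu(\la).\]
On the other hand, with Euler's gamma function,
\[1\le I_w(z)=\int\!\!\int_0^\infty2(1-\cos t^s\la)\,\frac{dt}{t^3}\,d\mu(\la)
=\frac{\pi}{2\,\Ga(\al)\sin(\pi\al/2)}\int|\la|^\al d\mu(\la).\]
Consequently,
\[\kappa\ge\frac2\pi\,\tht^{1-\al}(2\pi-\tht)\,\Ga(\al)\sin\frac{\pi\al}{2}.\]
For $s=2$ we let $\tht\to0$ and get $\kappa\ge4$. For $s=3$ we take $\tht=\pi/2$ and get
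\[\kappa\ge3\,(\pi/2)^{1/3}\,\Ga(2/3)\,\frac{\sqrt3}{2}>3\cdot1.16\cdot1.35\cdot0.866>4.\]
For $s\ge4$ we take $\tht=\pi$. Since $\al\le1/2$, we get
\[\kappa\ge\pi^{2-\al}\,\Ga(1+\al)\,\frac{\sin(\pi\al/2)}{\pi\al/2}>5.5\cdot0.88\cdot0.9>4.\quad\square\]

\section{Groups of Step Two}\label{S7}

Let $s=2$. Then $N=G$ and $x*y=x+y+\frac12[x,y]$. We call a linear functional $\la$ on $V_2$ and a nonnegative quadratic form $Q$ on $V$ compatible if
\[|\la([v,v'])|\le Q(v)+Q(v')\quad(v,v'\in V).\]
This is the classical condition for the existence of a Gaussian state \cite{MV}.

\begin{thm}\label{T71}
If $s=2$, then $\kappa$ is the infimum of $\La(Q_1+\cdots+Q_n)$ over all finite families of compatible pairs $(\la_j,Q_j)$ such that
\[\frac\pi2\sum_{j=1}^n|\la_j(z)|\ge|z|_*^2\quad(z\in V_2).\]
\end{thm}

{\em Proof.} Let $(\la,Q)$ be compatible and put $\phi(v+z)=\exp(i\la(z)-Q(v)/2)$ for $v\in V$, $z\in V_2$. Writing $Q(v,v')$ for the associated bilinear form, we have
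\[\phi(x^{-1}*y)=\phi(x^{-1})\,\phi(y)\exp\Big(Q(\bar x,\bar y)-\frac i2\,\la([\bar x,\bar y])\Big).\]
Compatibility means that the exponent is a positive semidefinite kernel. By Schur's product theorem, $\phi$ is positive definite. For its GNS pair $(U,w)$ we have $Q_w=Q$ and
\[I_w(z)=\int_0^\infty2\big(1-\cos t^2\la(z)\big)\frac{dt}{t^3}=\frac\pi2\,|\la(z)|.\]
Direct sums of such pairs show that $\kappa$ does not exceed the infimum.

Conversely, let $(U,w)$ be admissible and let $E$ be the spectral measure of the restriction of $U$ to $V_2$. For a bounded Borel set $B\subset V_2^*$ put
\[w_B=E(B)w,\quad\mu(B)=\|w_B\|^2,\quad\la_B=\int_B\la\,d\mu(\la),\quad Q_B=Q_{w_B}.\]
The commutator of $U(\tau v)-1$ and $U(\tau v')-1$ equals $(U(\tau^2[v,v'])-1)U(\tau v')U(\tau v)$. We evaluate the quadratic forms of both operators at $w_B$, divide by $\tau^2$, and let $\tau\to0$. The result is $|\la_B([v,v'])|\le2\|X_vw_B\|\,\|X_{v'}w_B\|$, so $(\la_B,Q_B)$ is compatible. We have $I_w(z)=\frac\pi2\int|\la(z)|\,d\mu(\la)$. Since $\Sigma$ is compact, for each $\eps>0$ there is a bounded $B$ with $\frac\pi2\int_B|\la(z)|\,d\mu>1-\eps$ on $\Sigma$. Splitting $B$ into finitely many sets $B_j$ of sufficiently small diameter we get $\frac\pi2\sum_j|\la_{B_j}(z)|>1-2\eps$ on $\Sigma$, while $\sum_jQ_{B_j}\le Q_w$. Hence the infimum is at most $\La(Q_w)/(1-2\eps)$. $\quad\square$

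The Heisenberg group is the case $V=\bR^2$, $V_2=\bR z_0$, $[v,v']=\det(v,v')z_0$. We denote by $K^\circ$ the polar body of $K$ and by $E_K$ the centered ellipse of least area containing $K$.

\begin{cor}\label{C72}
If $G$ is the Heisenberg group, then
\[\kappa=\frac{4\,|K^\circ|}{\pi}\,\inf_{\det Q=1}\La(Q).\]
If $\La=\La_0$, and in particular for every word metric on the discrete Heisenberg group, we have
\[c_2(B_R)\sim\frac2\pi\sqrt{|K^\circ|\,|E_K|\,\ln R}.\]
\end{cor}

{\em Proof.} The horizontal lift of a closed plane curve ends at $z_0$ times the enclosed signed area. By Busemann's isoperimetric inequality \cite{Bu} (see also \cite{DM}), the largest such area for curves of length $L$ is $L^2/(4|K^\circ|)$. Thus $|z_0|_*^2=4|K^\circ|$. In Theorem \ref{T71} we may change signs so that all $\la_j(z_0)$ are nonnegative and then add the pairs. So one pair suffices, and we may take $\la(z_0)=8|K^\circ|/\pi$. Compatibility now reads $2\sqrt{\det Q}\ge\la(z_0)$, which gives the first formula. If $\det Q=1$, the ellipse $\{Q\le\La_0(Q)\}$ has the area $\pi\La_0(Q)$. Hence the infimum of $\La_0(Q)$ is $|E_K|/\pi$. $\quad\square$

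For the standard generators, $K$ is the $\ell^1$ ball, $|K^\circ|=4$, $|E_K|=\pi$, and $\kappa=16/\pi$. For every left-invariant Riemannian metric, $K$ is an ellipse and $\kappa=4$. Finally, symmetric generating sets that project onto the integer points of a large disc give values of $\kappa$ arbitrarily close to $4$. Thus Theorem \ref{T61} is sharp even among word metrics.

\begin{cor}\label{C73}
With the standard generators, $\kappa=16/\pi$ for the discrete Heisenberg group of dimension $2k+1$, and $\kappa=16k/\pi$ for the direct product of $k$ copies of the three-dimensional one.
\end{cor}

{\em Proof.} In both cases $K$ is the convex hull of the vectors $\pm e_j,\pm e_j'$ ($1\le j\le k$) and $\La=\La_0$. Let $Q$ be the sum of the forms in a family as in Theorem \ref{T71}.

In the first group $[e_j,e_j']=z_0$ for all $j$. We have $|z_0|_*^2=16$, because a closed curve whose projections to the $k$ planes have the lengths $L_j$ encloses a total area of at most $\sum L_j^2/16$. Hence $16\le\frac\pi2(Q(e_1)+Q(e_1'))\le\pi\La_0(Q)$. Equality is attained by $\la(z_0)=32/\pi$ together with $16/\pi$ times the squared Euclidean norm.

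In the second group $|\sum_j\zeta_j[e_j,e_j']|_*=4\sum_j|\zeta_j|^{1/2}$. Taking all $\zeta_j=1$ we get
\[16k^2\le\frac\pi2\sum_j\big(Q(e_j)+Q(e_j')\big)\le\pi k\La_0(Q).\]
For the reverse estimate, let $\la_j=(32k/\pi)\zeta_j$ and let $Q_j$ be $16k/\pi$ times the squared Euclidean norm of the projection to the $j$th plane. By the Cauchy-Schwarz inequality, this family satisfies the condition of Theorem \ref{T71}. $\quad\square$

In any word metric $c_2(B_2)\le4$, as one sees by mapping $B_2$ to the vertices of a regular simplex. Since $\kappa$ can be arbitrarily large, there are no constants $c_\Ga$ for which $c_2(B_R)/(c_\Ga\sqrt{\ln R})$ lies between two universal positive bounds for all $R\ge2$.

\begin{cor}\label{C74}
There are two Cayley graphs of polynomial growth with isometric asymptotic cones for which $\kappa=32/(\pi\sqrt3)$ and $\kappa=24/(\pi\sqrt3)$, respectively.
\end{cor}

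{\em Proof.} Let $\si$ be the automorphism $v+z\mapsto-v+z$ of the Heisenberg group $G$, and let $t_1,t_2,t_3\in V$ be Euclidean unit vectors with sum zero. The involutions $a_j=t_j\si$ of $G\rtimes\langle\si\rangle$ form a set $S$ and generate a group $\Ga$. The words of even length form the lattice $H$ generated by $a_1a_2$ and $a_2a_3$. On $H$, the word metric of $S$ is twice that of $S'=\{a_ia_j:i\ne j\}$. Hence the asymptotic cones of $(\Ga,S)$ and $(H,S')$ are isometric by a dilation. Since $\overline{a_ia_j}=t_i-t_j$, the body $K$ is a regular hexagon for both, and Corollary \ref{C72} gives $\kappa=24/(\pi\sqrt3)$ for $(H,S')$.

For $(\Ga,S)$ the hexagon has the circumradius $\sqrt3/2$, so $|K^\circ|=8/\sqrt3$. The edge vectors of a placement are $\pm(t_j-y)$, where $y\in V$ is arbitrary. If $\det Q=1$, then
\[\La(Q)=\min_y\max_jQ(t_j-y)\ge\frac13\sum_jQ(t_j)=\frac12\,{\rm tr}\,Q\ge1,\]
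with equality for the Euclidean form. Corollary \ref{C72} now gives $\kappa=32/(\pi\sqrt3)$. $\quad\square$

\end{document}
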